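\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\rev}{\textsc{Rev}}
\newcommand{\opt}{\textsc{Opt}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\G}{\mathcal{G}}

\begin{document}
\title{Pricing Paths in Tree-Like Networks:\\ The Approximation Threshold is $(\log N)^{1/2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider item pricing when the items are the edges of a network and every buyer wants a path between two terminals. On trees this is the tollbooth problem. Its best published approximation ratio, $O(\log n/\log\log n)$ for $n$ edges, dates from 2010. For networks of bounded treewidth, obtaining any sublogarithmic ratio has been an open question.

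We determine the correct power of the logarithm for both problems. For $N$ edges and buyers on a network of fixed treewidth, we give a deterministic polynomial-time $O(\sqrt{\log N\log\log N})$-approximation. We also show that a ratio of $(\log N)^{1/2-\eps}$ is impossible, already on trees, unless NP has quasi-polynomial-time algorithms. The algorithm extends, with a larger exponent that is still below $1$, to Stackelberg toll setting, where buyers value different routes differently.
\end{abstract}

\section{Introduction}

Posting one price per item is the most common way to sell, and choosing the prices is a basic problem of algorithmic mechanism design. With $N$ items and buyers, charging the same price for every item gives an $O(\log N)$-approximation to the optimal revenue \cite{GHK,BBM}. For unstructured demands there is evidence that one cannot do much better \cite{DFHS}. The question is therefore how much structure in the demands helps.

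\paragraph{From ordered items to networks.}
Chawla, Rezvan, Teng and Tzamos \cite{CRTT} answered this question for items that are ordered by quality. Their PTAS regards the items as points on a line and prices the \emph{upgrades} between consecutive points. Every buyer starts at the bottom of the line.

Now suppose that the product line branches and that customers already own different versions. The upgrades then form a network. A buyer wants to move from one vertex to another, and takes the cheapest route if she can afford it. The same model describes tolls on roads and communication links.

On a tree, this is the \emph{tollbooth problem} of Guruswami et al.~\cite{GHK}, who proved it APX-hard. A PTAS is known when the tree is a path \cite{GR}. For general trees with $n$ edges, Elbassioni et al.~\cite{ERRS} obtained the ratio $O(\log n)$, and Gamzu and Segev \cite{GS} improved it to $O(\log n/\log\log n)$. Turko and Byrka \cite{TB} extended the latter bound to cactus graphs. They asked whether any sublogarithmic ratio is possible for bounded treewidth.

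\paragraph{The approximability of item pricing.}
Our main result improves the ratio for trees almost quadratically, and it holds for every fixed treewidth.

\begin{theorem}\label{thm:intro-alg}
For $m$ buyers on a directed or undirected network with $n$ edges and fixed treewidth, an $O(\sqrt{\log N\log\log N})$-approximate item pricing can be computed in deterministic polynomial time, where $N=n+m$.
\end{theorem}

In the Bayesian input model of \cite{CRTT}, with arbitrary probabilities and values in $[1,R]$, the same bound holds with $N=nR$. The Gamzu--Segev ratio depends on $n$ alone, so it remains preferable when the values span a huge range and the number of buyers is also huge.

The square root is inherent in the problem.

\begin{theorem}\label{thm:intro-hard}
Fix $\eps>0$. Unless NP has quasi-polynomial-time algorithms, no polynomial-time algorithm approximates the tollbooth problem on trees within $(\log N)^{1/2-\eps}$. This holds even if all values are integers in $[1,N]$.
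\end{theorem}

Thus the optimal exponent is $1/2$ for every fixed treewidth $k\ge1$. We do not determine the lower-order factors or the best dependence on $k$.

\paragraph{Extensions.}
In the toll setting model of Labb\'e, Marcotte and Savard \cite{LMS}, edges also carry travel costs and some edges cannot be tolled. A buyer then trades the quality of a route against its price. A uniform price gives a logarithmic approximation \cite{BHK}. For treewidth $k$, integer costs, and integer values up to $R$, we obtain the ratio $(\log nR)^{1-\Omega(1/k)}$ (Theorem~\ref{thm:costs}).

\paragraph{Our techniques.}
Let $W$ be the total value of the buyers. A uniform price earns about $W/\log N$. We design a second algorithm that earns about $\opt^2/W$, up to a $\log\log N$ factor. The better of the two earns at least their geometric mean, in which $W$ cancels.

The second algorithm cuts each buyer's route at a small separator. Once the distances across the separator are fixed, the two halves can be priced independently. A linear program ensures that each half is priced suitably with probability $z$, so that both are with probability $z^2$.

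The hard instances make both algorithms tight. They have $Q$ levels, with $Q$ price scales on each level. To earn revenue on one level, the seller must give away some of the subtrees below it. In a good instance a $1/Q$ fraction of the subtrees suffices, so all levels are profitable together. In a bad instance an entropy argument shows that only a few levels' worth of revenue can be collected.

\subsection{Other related work}
Pricing on a star is graph vertex pricing. It has a $4$-approximation \cite{BB}, and improving on $4$ is Unique-Games-hard \cite{Lee}. See \cite{CLN} for the hardness of general single-minded pricing, and \cite{HKP} for a recent variant of the tollbooth problem.

We borrow several ideas. Grouping buyers by the level of a decomposition that separates their terminals comes from \cite{ERRS,GS}. Linear programs that remember ancestors in a shallow decomposition, and are rounded from the top down, appear in \cite{GTW,DKL,BLR}. Encoding a discrete choice as a price scale is standard in pricing reductions \cite{CLN,Lee}. Our basic gadget is the $q$-ary noise test of \cite{KKMO}. We analyze its powers through an operator norm on nonnegative functions, in the spirit of \cite{DS}. That analysis adapts two classical arguments from analysis: Maurey--Nikishin factorization and Marcinkiewicz interpolation.

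\subsection{Organization}
Section~\ref{sec:warmup} presents the two elementary facts behind the square root. Section~\ref{sec:main} contains the algorithm and the lower bound, and Section~\ref{sec:costs} adds travel costs. The gadget for the lower bound is constructed in the appendix.

\section{Definitions}

A seller owns a network with $n\ge2$ edges, each directed or undirected and each in unlimited supply. There are no isolated vertices. We write $k$ for the treewidth of the underlying undirected graph.

\paragraph{Buyers.}
There are $m$ buyer types. Type $j$ has probability $w_j$, a value $v_j\in[1,R]$, and terminals $s_j\neq t_j$, with $t_j$ reachable from $s_j$. The \emph{welfare} is $W=\sum_j w_jv_j$. We put $\Lambda=\log_2(4nR)$.

\paragraph{Item Pricings.}
A pricing $p$ gives each edge a price $p_e\ge0$. Let $d_p(s,t)$ be the price of a cheapest path from $s$ to $t$. Type $j$ pays $\rev_p(j)=d_p(s_j,t_j)$ if this is at most $v_j$, and pays $0$ otherwise. We write $\rev_p=\sum_jw_j\rev_p(j)$ and $\opt=\max_p\rev_p$.

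\paragraph{Input Model.}
The types are listed explicitly and all numbers are written in binary. Theorems~\ref{thm:intro-alg} and~\ref{thm:intro-hard} refer to the usual form of the tollbooth problem, in which $w_j=1/m$ and types may repeat. In that case we may assume $R\le2m$, at the loss of a factor $2$. Indeed, a suitable uniform price extracts the largest value $v_{\max}$ in full, so $\opt\ge v_{\max}/m$. Buyers with value below $v_{\max}/(2m)$ contribute at most half of this. We discard them and rescale, after which $\Lambda=O(\log N)$.

\section{Warm-Up: Revenue versus Welfare}\label{sec:warmup}

The first fact is the guarantee of uniform pricing \cite{GHK}.

\begin{lemma}\label{lem:uniform}
Pricing all edges at the best power of two in $(\frac1{2n},R]$ earns at least $W/(2\Lambda)$.
\end{lemma}
\begin{proof}
There are at most $\Lambda$ such prices. Suppose that the route of type $j$ with the fewest edges has $h_j$ edges. One of the prices lies in $(v_j/(2h_j),v_j/h_j]$, and at that price she pays more than $v_j/2$. Now average over the prices.
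\end{proof}

The second fact bounds the cost of meeting two requirements independently.

\begin{lemma}\label{lem:square}
Let $X,Y\in[0,1]$ be conditionally independent given a finite random variable $T$. If $0\le z_\tau\le\min\{\E[X\one_{T=\tau}],\E[Y\one_{T=\tau}]\}$ for all $\tau$, then $\E[XY]\ge(\sum_\tau z_\tau)^2$.
\end{lemma}
\begin{proof}
Summing over the values $\tau$ of positive probability and using Cauchy--Schwarz,
\[
\E[XY]=\sum_\tau\frac{\E[X\one_{T=\tau}]\,\E[Y\one_{T=\tau}]}{\Pr[T=\tau]}\ge\sum_\tau\frac{z_\tau^2}{\Pr[T=\tau]}\ge\Big(\sum_\tau z_\tau\Big)^2.\qedhere
\]
\end{proof}

\section{Item Pricing in Networks of Bounded Treewidth}\label{sec:main}

\subsection{A square-root-logarithmic approximation}

Theorem~\ref{thm:intro-alg} is a special case of the following result.

\begin{theorem}\label{thm:alg}
There is a deterministic algorithm, with running time $\Lambda^{O(k^2)}$ times a polynomial in the input size, that finds a pricing with revenue at least
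\[
\frac{\opt^2}{2^{O(k)}\,W\log\Lambda}.
\]
The better of this pricing and a uniform pricing is a $2^{O(k)}\sqrt{\Lambda\log\Lambda}$-approximation.
\end{theorem}

\begin{proof}
The second claim follows from the first and Lemma~\ref{lem:uniform} by taking the geometric mean. The proof of the first claim has four steps.
\begin{enumerate}
\item We restrict the prices to a small grid.
\item We approximate distances by small tables computed along a tree decomposition.
\item We express each buyer's payment through pairs of tests, one at each of her terminals.
\item We optimize over the tests with a linear program.
\end{enumerate}

In time $2^{O(k)}\poly(n)$ one can compute a rooted binary tree decomposition of depth $O(\log n)$ whose bags have size at most $\kappa=O(k)$ \cite{Kor,BH}. Thus each node $x$ has a bag $B_x$ of vertices, the ends of each edge share a bag, and the nodes whose bags contain a given vertex form a connected subtree.

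By attaching balanced binary trees of copies of bags, we may assume two more properties. Every internal node $x$ has exactly two children, denoted $x'$ and $x''$. Every edge $e$ and every vertex $u$ has a leaf of its own, $\ell(e)$ or $\ell(u)$, whose bag contains it. Let $D=O(\log n)$ be the resulting depth. An edge is \emph{below} $x$ if its leaf lies in the subtree of $x$.

\paragraph{Step 1.}
Let $\delta=1/(4D)$, and let $\gamma$ be the largest power of two not exceeding $1/(4n^2)$. The grid $\Pi$ consists of $0$, $\infty$, and the numbers in $[\gamma,2nR]$ with at most $1+\lceil\log_2(1/\delta)\rceil$ significant binary digits. Then $|\Pi|=\Lambda^{O(1)}$, and rounding a number in $[\gamma,2nR]$ down to $\Pi$ loses a factor of at most $1+\delta$. A \emph{grid pricing} has all its prices in $\Pi\cap[0,R]$.

Take an optimal pricing and cap its prices at $R$. This does not change the payment of any type that was buying. Round the prices down to obtain a grid pricing $p^*$. A type that paid $d$ still buys, and pays at least $\frac45d-\frac1{4n}$. The uniform price $1/n$ sells to everyone, so $\opt\ge1/n$. Therefore
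\begin{equation}\label{eq:grid}
\rev_{p^*}\ge\opt/2.
\end{equation}

\paragraph{Step 2.}
A grid pricing $p$ defines two kinds of tables with entries in $\Pi$.
\begin{itemize}
\item The \emph{inside table} $I_x$ estimates the distances between vertices of $B_x$ that use only edges below $x$.
\item For an ancestor $A$ of $x$, possibly $x$ itself, the \emph{global table} $O_{A,x}$ estimates $d_p$ between vertices of $B_A\cup B_x$.
\end{itemize}
To \emph{merge} tables, regard their entries as lengths of directed arcs, compute shortest paths in the union of these arcs, and round down to $\Pi$. Diagonal entries are always $0$.

At a leaf, $I_x$ is exact. At an internal node, $I_x$ is the merge of $I_{x'}$ and $I_{x''}$, evaluated on $B_x$. At the root $x$, we set $O_{x,x}=I_x$. For a child $x'$ of a node $x$ and an ancestor $A$ of $x$, the table $O_{A,x'}$ is the merge of $O_{A,x}$, $I_{x'}$ and $I_{x''}$, evaluated on $B_A\cup B_{x'}$. Finally, $O_{x',x'}$ is the restriction of $O_{x,x'}$ to $B_{x'}$. The child $x''$ is treated in the same way.

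\begin{lemma}\label{lem:tables}
Every entry $O_{A,x}(u,u')$ lies between $(1+\delta)^{-2D}d_p(u,u')$ and $d_p(u,u')$.
\end{lemma}
\begin{proof}
We first check that the rules are exact if nothing is rounded. Consider the rule for $O_{A,x'}$. Every arc represents a walk in the network, so the merge does not underestimate any distance. Conversely, take a cheapest path between two vertices of $B_A\cup B_{x'}$. Split it into maximal pieces whose edges are all below $x'$, all below $x''$, or all not below $x$.

An endpoint of a piece of the first kind lies in a bag of the subtree of $x'$. It also lies in $B_{x'}$ or in a bag outside that subtree. By the connectivity property it lies in $B_{x'}$. Likewise, pieces of the second kind have their endpoints in $B_{x''}$, and pieces of the third kind have theirs in $B_A\cup B_x$. So each piece can be replaced by an arc that is no longer. The rule for $I_x$ is checked in the same way, with two kinds of pieces.

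Shortest-path distances are monotone and homogeneous in the arc lengths. Every finite nonzero number that we round lies in $[\gamma,nR]$. By induction, an inside table at height $i$ loses a factor of at most $(1+\delta)^i$, and a global table at depth $i$ loses at most $(1+\delta)^{D+i}$.
\end{proof}

\paragraph{Step 3.}
Fix a type $j$, and let $A=A_j$ be the lowest common ancestor of $\ell(s_j)$ and $\ell(t_j)$. Every path from $s_j$ to $t_j$ meets $B_A$. For $u\in B_A$, put
\[
\alpha_u=O_{A,\ell(s_j)}(s_j,u),\qquad \beta_u=O_{A,\ell(t_j)}(u,t_j).
\]
Write $d=d_p(s_j,t_j)$. Since $(1+\delta)^{2D}\le2$, Lemma~\ref{lem:tables} gives
\begin{equation}\label{eq:estimate}
d/2\le\min_{u\in B_A}(\alpha_u+\beta_u)\le d.
\end{equation}

The buyer pays a good price if some route is affordable and no route is cheap. A \emph{pattern} is a pair $\pi=(u^*,S)$ with $u^*\in B_A$ and $S\subseteq B_A$. The vertex $u^*$ names an affordable route, and $S$ says which routes are expensive in their first half. There are at most $P=\kappa2^\kappa$ patterns. With $\min\emptyset=\infty$, define the tests
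\[
X_{j,\pi}=\one[\alpha_{u^*}\le v_j]\cdot\min\Big\{1,\min_{u\in S}\frac{\alpha_u}{v_j}\Big\},\qquad
Y_{j,\pi}=\one[\beta_{u^*}\le v_j]\cdot\min\Big\{1,\min_{u\in B_A\setminus S}\frac{\beta_u}{v_j}\Big\}.
\]

\begin{lemma}\label{lem:tests}
For every grid pricing $p$ and every type $j$,
\[
v_j\max_\pi\min\{X_{j,\pi},Y_{j,\pi}\}\ge\frac{\rev_p(j)}4
\qquad\text{and}\qquad
\rev_{p/4}(j)\ge\frac{v_j}4\max_\pi X_{j,\pi}Y_{j,\pi}.
\]
\end{lemma}
\begin{proof}
For the first inequality we may assume $d\le v_j$. Let $u^*$ attain the minimum in \eqref{eq:estimate}, and let $S=\{u:\alpha_u\ge\beta_u\}$. Both indicators equal $1$. Also $\max\{\alpha_u,\beta_u\}\ge d/4$ for every $u$, so both tests are at least $d/(4v_j)$.

For the second, suppose that $X_{j,\pi}Y_{j,\pi}>0$. Then $\alpha_{u^*}+\beta_{u^*}\le2v_j$, so $d\le4v_j$ and the buyer pays $d/4$ under $p/4$. For every $u$, whether or not it is in $S$, we have $\alpha_u+\beta_u\ge v_j\min\{X_{j,\pi},Y_{j,\pi}\}$. Hence $d\ge v_jX_{j,\pi}Y_{j,\pi}$.
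\end{proof}

\paragraph{Step 4.}
We state this step for arbitrary tests, since we use it again in Section~\ref{sec:costs}.

\begin{lemma}\label{lem:round}
Give each type $j$ a weight $\mu_j>0$ and at most $P$ pairs of efficiently computable tests with values in $[0,1]$. Suppose that $X_{j,\pi}$ depends only on $O_{A_j,\ell(s_j)}$, and $Y_{j,\pi}$ only on $O_{A_j,\ell(t_j)}$. Let $V$ be the maximum of $\sum_j\mu_j\max_\pi\min\{X_{j,\pi},Y_{j,\pi}\}$ over grid pricings. In time $\Lambda^{O(\kappa^2)}$ times a polynomial in $P$ and the input size, we can find a grid pricing with
\[
\sum_j\mu_j\max_\pi X_{j,\pi}Y_{j,\pi}\ge\frac{V^2}{gP^2\sum_j\mu_j},\qquad\text{where } g=O(\kappa^2\log\Lambda).
\]
\end{lemma}
\begin{proof}
Split the depths of the internal nodes into $g=O(\kappa^2\log\Lambda)$ blocks, each of at most $h=\lceil D/(\kappa^2\log\Lambda)\rceil$ consecutive depths. Assign type $j$ to the block containing the depth of $A_j$. Fix a pricing that attains $V$. Let $V_b$ be the contribution of block $b$ to $V$, and let $M_b$ be the total weight of its types. Empty blocks are ignored. By Cauchy--Schwarz,
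\[
V^2\le\Big(\sum_bM_b\Big)\Big(\sum_bV_b^2/M_b\Big).
\]
It therefore suffices to achieve $V_b^2/(P^2M_b)$ for each block $b$ and return the best result. Fix $b$, and consider only its types from now on. Call an internal node \emph{recorded} if its depth lies in block $b$.

\emph{States and moves.}
A \emph{state} $\sigma$ of a node $x$ lists candidate tables $I_x$ and $O_{x,x}$. For each recorded proper ancestor $A$, it also lists
\[
I_A,\quad O_{A,A},\quad I_{A'},\quad I_{A''},\quad O_{A,x}.
\]
The two tables of a root state must be equal. The inside table of a leaf state must come from a grid pricing. A \emph{move} at an internal node $x$ is a triple $\tau=(\sigma,I_{x'},I_{x''})$ such that merging $I_{x'}$ and $I_{x''}$ gives the table $I_x$ of $\sigma$. By the rules of Step 2, a move determines the states of both children. We allow only moves that produce valid states, and keep only states that are reachable from a root state.

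Each node has at most $|\Pi|^{O(\kappa^2h)}=\poly(n)\Lambda^{O(\kappa^2)}$ states and moves. Every grid pricing gives a consistent choice of states and moves on the whole tree. Conversely, in any consistent choice the leaves specify a grid pricing, and all the tables are the tables of that pricing.

The move at a recorded node $A$ can be read off from the state of any proper descendant. Indeed, the only parts of the move that are not stored there are the tables $O_{A_0,A}$ for recorded proper ancestors $A_0$ of $A$. These can be recomputed, because all the nodes between $A_0$ and $A$ are recorded. We write $\sigma\succ\tau$ if the state $\sigma$ shows the move $\tau$.

\emph{The linear program.}
There are nonnegative variables $y_{x,\sigma}$ for states, $y_{x,\tau}$ for moves, and $z_{j,\pi,\tau}$ for moves $\tau$ at $A_j$. We maximize $\sum_{j,\pi,\tau}\mu_jz_{j,\pi,\tau}$ subject to
\begin{align*}
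\sum_\sigma y_{\mathrm{root},\sigma}&=1,\\
y_{x,\sigma}&=\sum_{\tau\text{ starting from }\sigma}y_{x,\tau}&&\text{for internal }x,\\
y_{c,\sigma}&=\sum_{\tau\text{ giving $c$ the state }\sigma}y_{x,\tau}&&\text{for each child $c$ of }x,\\
z_{j,\pi,\tau}&\le\sum_{\sigma\succ\tau}y_{\ell(s_j),\sigma}X_{j,\pi}(\sigma),\\
z_{j,\pi,\tau}&\le\sum_{\sigma\succ\tau}y_{\ell(t_j),\sigma}Y_{j,\pi}(\sigma).
\end{align*}
The fixed pricing gives an integral $y$, so the optimum is at least $V_b$.

\emph{Rounding.}
Take an optimal solution and draw the root state according to $y$. At a node $x$ in state $\sigma$, choose a move $\tau$ starting from $\sigma$ with probability $y_{x,\tau}/y_{x,\sigma}$. Then continue independently in the two subtrees. By induction on the depth, every state and every move occurs with the probability given by its variable.

Let $T$ be the move chosen at $A_j$. The last two constraints say that $z_{j,\pi,\tau}$ is at most $\E[X_{j,\pi}\one_{T=\tau}]$ and at most $\E[Y_{j,\pi}\one_{T=\tau}]$. The leaves $\ell(s_j)$ and $\ell(t_j)$ lie under different children of $A_j$, so their states are independent given $T$. By Lemma~\ref{lem:square} and Cauchy--Schwarz,
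\begin{equation}\label{eq:rounded}
\E\sum_{j,\pi}\mu_jX_{j,\pi}Y_{j,\pi}\ge\sum_{j,\pi}\mu_j\Big(\sum_\tau z_{j,\pi,\tau}\Big)^2\ge\frac{V_b^2}{PM_b}.
\end{equation}

To derandomize, fix the root state and then the moves from the top down, never decreasing the conditional expectation of the sum in \eqref{eq:rounded}. Each term involves two leaves of a Markov process on a tree, so its conditional expectation can be computed by dynamic programming. Finally, replacing the sum over $\pi$ by a maximum loses a factor of at most $P$.
\end{proof}

Apply Lemma~\ref{lem:round} to the tests of Step 3, with $\mu_j=w_jv_j$. By \eqref{eq:grid} and Lemma~\ref{lem:tests}, $V\ge\opt/8$. By Lemma~\ref{lem:tests} again, the resulting pricing $p$ satisfies
\[
\rev_{p/4}\ge\frac{\opt^2}{256\,gP^2W}.
\]
Since $gP^2=2^{O(k)}\log\Lambda$, the theorem follows.
\end{proof}

\subsection{Hardness of improving the exponent}\label{sec:hard}

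We now prove Theorem~\ref{thm:intro-hard}. Expectations over a finite set are uniform unless another distribution is named, and $\nu(Z)$ denotes the density of a subset $Z$.

A \emph{routing game} $\G$ has a set $\X$ of sources, a set $\Omega$ of targets, and $Q\ge2$ options. For each source $x$ and option $a$ there is a distribution $\mu_{x,a}$ on $\Omega$. It is given as the uniform distribution on a list of $\Delta$ targets, with repetitions allowed. We require \emph{balance}: for each $a$, the average of $\mu_{x,a}$ over $x$ is uniform on $\Omega$. The \emph{size} of the game is $|\X||\Omega|\Delta$. For a function $f\ge0$ on $\Omega$, let
\[
Mf(x)=\max_a\E_{\omega\sim\mu_{x,a}}f(\omega).
\]
The operator $M$ is monotone, positively homogeneous and subadditive.
\begin{itemize}
\item The game is \emph{$c$-complete} if some $Z\subseteq\Omega$ has $\nu(Z)=1/Q$ and $\E M\one_Z\ge c$.
\item The game is \emph{$K$-sound}, for $K\ge1$, if $\E Mf\le K(\E f+1/Q)$ for all $f:\Omega\to[0,1]$.
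\end{itemize}
In a complete game the sources can steer their traffic into a small set of targets. In a sound game the traffic stays spread out, whichever options they choose.

The power $\G^h$ has $h$-tuples as its sources, targets and options, with product distributions. It is again balanced. The following lemma is proved in Appendix~\ref{sec:appendix}.

\begin{lemma}\label{lem:game}
Let $1/\theta\ge10$ be an integer. There are a constant $q$ and a polynomial-time map from 3SAT formulas to routing games $\G$ with $q$ options, with the following property. For every $h\ge1$ and $Q=q^h$, the game $\G^h$ is $Q^{-\theta}$-complete if the formula is satisfiable, and $Q^{5\theta}$-sound otherwise.
\end{lemma}

\begin{lemma}\label{lem:tree}
From a routing game of size $S$ with $Q$ options and $|\X|\ge2$, we can construct in time $2^{O(Q^2)}S^{O(Q)}$ a tollbooth instance with an explicit list of buyers and integer values in $[1,N]$. In a known unit, its optimal revenue is at least $cQ/4$ if the game is $c$-complete, and is $O(K\log Q)$ if the game is $K$-sound.
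\end{lemma}

\begin{proof}
Take the complete rooted tree of depth $Q$ in which the children of each internal vertex are indexed by $\X\times\Omega$. Write $p(s)$ for the price of the edge from $s$ to its parent.

For $0\le i<Q$ and $a\in\{1,\dots,Q\}$, the buyers of \emph{class} $(i,a)$ have value $v_{i,a}=2^{2Qi+a}$. Their terminals $s,t$ come from the following experiment.
\begin{enumerate}
\item Choose a uniform vertex $u$ at depth $i$ and a uniform child $s$ of $u$. Let $(x,\omega')$ be the index of $s$.
\item Draw $\omega\sim\mu_{x,a}$ and a uniform $x'\in\X$. Let $s'$ be the child of $u$ with index $(x',\omega)$.
\item Choose a uniform leaf $t$ in the subtree of $s'$.
\end{enumerate}
In every class the experiment has $U=(|\X||\Omega|)^Q|\X|\Delta$ equally likely outcomes. For each outcome with $s\ne s'$, create $2^{2Q^2}/v_{i,a}$ buyers. Their path costs $p(s)+d_p(u,t)$. The bound on the construction time follows. Class $(0,1)$ alone has at least $2^{2Q^2-1}$ buyers, so all values are at most $N$.

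We measure the sum of the payments in units of $2^{2Q^2}U$. Class $(i,a)$ then contributes the expected payment in its experiment divided by $v_{i,a}$, where an outcome with $s=s'$ pays nothing.

\paragraph{Completeness.}
Let $Z$ witness completeness, and let $a(x)$ maximize $\mu_{x,a}(Z)$. Call a vertex \emph{active} if no vertex on its path from the root, itself included, has an index in $\X\times Z$. If $s$ is active, has depth $i+1$ and has index $(x,\omega')$, set $p(s)=v_{i,a(x)}$. All other edges are free.

If $s$ is active, $a=a(x)$ and $\omega\in Z$, then $s'\neq s$ and the path from $u$ to $t$ is free. Such a buyer pays her full value. The event that $s$ is active has probability $(1-1/Q)^{i+1}\ge1/4$ and is independent of $x$. So each of the $Q$ depths contributes at least $c/4$.

\paragraph{Soundness.}
Fix any pricing. We bound the two parts of the payment separately. For an upper bound we may also charge the outcomes with $s=s'$ as if they were buyers.

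Consider first the part $d_p(u,t)$. By balance, in every class $t$ is a uniform leaf and $u$ is its ancestor at depth $i$. Fix $t$, and let $d_i$ be its distance from that ancestor. The numbers $d_i$ are nonincreasing. The values $v_{i,a}$ at least double at each step in lexicographic order. Summing from the first class with $d_i\le v_{i,a}$, we get
\[
\sum_{i,a}\frac{d_i}{v_{i,a}}\one[d_i\le v_{i,a}]\le2.
\]
So this part contributes at most $2$ in total.

Now consider the part $p(s)$. Call a vertex $s$ at depth $i+1$ \emph{heavy} if $p(s)>2^{2Qi-Q}$, and let $H(s)$ be the indicator of this event. Vertices that are not heavy contribute at most $\sum_{i,a}2^{-Q-a}\le1$.

A heavy vertex at depth $i+2$ or more is unaffordable to every class $(i,a)$. Let $F(u)$ be the probability that a uniform path from $u$ down to a leaf meets no heavy vertex strictly below $u$. Thus $F=1$ at the leaves, and $F(u)=\E[(1-H(s))F(s)]$ for a uniform child $s$ of $u$.

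Fix an internal vertex $u$. Let $f(\omega)$ be the average of $F$ over its children with index in $\X\times\{\omega\}$. Given $s$ and $a$, a purchase has probability at most $\E_{\omega\sim\mu_{x,a}}f(\omega)\le Mf(x)$. Moreover, $\sum_a\frac{p(s)}{v_{i,a}}\one[p(s)\le v_{i,a}]\le2$. Conditioned on $u$, the heavy children therefore contribute at most
\begin{equation}\label{eq:heavy}
2\,\E[H(s)Mf(x)].
\end{equation}

We charge this quantity to a potential. Define
\[
G=F+1/Q,\qquad \phi(z)=z\ln(Qz),\qquad \psi(r)=r\ln r-r+1.
\]
Let $\bar G=\E G(s)$ and
\[
J=\E\phi(G(s))-\phi(\bar G)=\bar G\,\E\psi(G(s)/\bar G).
\]
We have $G(u)=\bar G-\E[H(s)F(s)]$, and $\phi'\ge1$ on $[1/Q,\infty)$. Hence
\begin{equation}\label{eq:potential}
\E\phi(G(s))-\phi(G(u))\ge J+\E[H(s)F(s)].
\end{equation}

The function $\psi$ is convex and nonnegative, with $\psi(1)=0$, $\psi(1/2)>1/7$ and $\psi'(2)>1/2$. So $1\le2r+7\psi(r)$ and $(r-2)_+\le2\psi(r)$ for all $r>0$. Substitute $r=G(s)/\bar G$. Using Jensen's inequality in the second line, we obtain
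\begin{align*}
\bar G\,\E H(s)&\le2\E[H(s)F(s)]+2/Q+7J,\\
\E(f-2\bar G)_+&\le\E(G(s)-2\bar G)_+\le2J.
\end{align*}
Now $Mf\le2\bar G+M(f-2\bar G)_+$. Apply soundness to $(f-2\bar G)_+$, and then use the last two bounds and \eqref{eq:potential}:
\begin{align*}
\E[H(s)Mf(x)]&\le2\bar G\,\E H(s)+K(2J+1/Q)\\
&\le16K\big(\E\phi(G(s))-\phi(G(u))\big)+5K/Q.
\end{align*}
Average over $u$ at each depth and sum over the $Q$ depths. The potential telescopes, and $0\le\phi(G)\le2\ln(Q+1)$. The terms \eqref{eq:heavy} thus sum to $O(K\log Q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro-hard}]
Assume $\eps<1/2$, and apply Lemma~\ref{lem:game} with $\theta\le\eps/4$ to a formula of length $n_0$. Choose the least $h$ such that $Q=q^h\ge(\log n_0)^2$. The size $S$ of $\G^h$ satisfies $\log S=O(h\log n_0)=O(Q)$. So Lemma~\ref{lem:tree} runs in time $2^{O(Q^2)}$, which is quasi-polynomial in $n_0$, and produces an instance with $\log N=O(Q^2)$.

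The optimal revenues in the satisfiable and unsatisfiable cases differ by a factor of $\Omega(Q^{1-6\theta}/\log Q)$. For large $n_0$ this exceeds $(\log N)^{1/2-\eps}=O(Q^{1-2\eps})$. An algorithm with that ratio would therefore decide 3SAT in quasi-polynomial time.
\end{proof}

\section{Item Pricing with Travel Costs}\label{sec:costs}

We now let each edge have an integer travel cost $c_e\ge0$, and we allow some edges to be \emph{toll-free}, with price fixed at $0$. The values are integers, at most $R$. The utility of type $j$ for a route is $v_j$ minus its travel cost and its price. She takes the best route or stays out, breaking ties in the seller's favor. The seller receives only the price.

\begin{theorem}\label{thm:costs}
For every fixed $k$, item pricing with travel costs on networks of treewidth $k$ has a deterministic polynomial-time $O(\Lambda^{1-\xi})$-approximation, where $\xi=\Omega(1/k)$.
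\end{theorem}

The payment is no longer a distance. Following \cite{BBM,CTT,CRTT}, we replace it by the change in the buyer's utility between two scalings of the prices.

\begin{proof}
If type $j$ has a toll-free route of cost less than $v_j$, lower $v_j$ to the least cost of such a route. This changes no payment. Put $b_j=v_j-d_c(s_j,t_j)$, discard the types with $b_j\le0$, and redefine $W=\sum_jw_jb_j$. The utility of type $j$ is $b_j-L_j(p)$, where
\[
L_j(p)=\min\{b_j,\ d_{c+p}(s_j,t_j)-d_c(s_j,t_j)\}.
\]
Let $\Gamma_j(p)=L_j(p)-L_j(p/2)$. Under either of $p$ and $p/2$, the buyer could repeat the choice she makes under the other. Hence
\begin{equation}\label{eq:sandwich}
\rev_p(j)/2\le\Gamma_j(p)\le\rev_{p/2}(j).
\end{equation}

A uniform price of at most $1/(2n)$ on the tollable edges gives $L_j\le b_j/2$. A uniform price of at least $R$ gives $L_j=b_j$. Summing \eqref{eq:sandwich} over the powers of two in between shows that some uniform price earns $\Omega(W/\Lambda)$. Set $\xi=1/(8\kappa+3)$. If $\opt\le\Lambda^{-\xi}W$, this price is good enough. So assume $\opt>\Lambda^{-\xi}W$; the algorithm returns the better of the uniform pricing and the pricing below.

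\paragraph{Step 1.}
Choose a rational $\eta\in[\Lambda^{-\xi}/64,\Lambda^{-\xi}/32]$. Define $\Pi$ as before, now with $\delta=\eta/(4D)$ and with $\gamma$ a power of two in $(\frac\eta{4n},\frac\eta{2n}]$. We still have $|\Pi|=\Lambda^{O(1)}$. Grid prices on tollable edges are now $0$ and the elements of $\Pi\cap[2\gamma,2R]$, so their halves also lie in $\Pi$.

Capping an optimal pricing at $2R$ does not change $\Gamma_j$. Rounding it down to a grid pricing $p^*$ lowers $L_j$ by at most $\delta b_j+2n\gamma\le2\eta b_j$, and does not raise $L_j$ at the halved prices. By \eqref{eq:sandwich},
\[
\sum_jw_j\Gamma_j(p^*)\ge\opt/2-2\eta W.
\]

\paragraph{Step 2.}
We keep tables for both of the length functions $c+p$ and $c+p/2$. The exact tables for $c$ are known in advance. We store and round only the \emph{excess} of an entry over its value for $c$.

In a merge, each new excess is a minimum of terms, each a nonnegative integer plus a sum of old excesses. This operation is monotone, and it scales by at least $t$ when the old excesses are scaled by $t\le1$. Finite nonzero excesses lie in $[\gamma,2nR]$. The proof of Lemma~\ref{lem:tables} therefore shows that every excess is underestimated by a factor of at most $(1+\delta)^{2D}\le1+\eta$. Lemma~\ref{lem:round} also still applies, because it uses only the size of the tables and the local form of their rules.

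\paragraph{Step 3.}
For $u\in B_{A_j}$ on some walk from $s_j$ to $t_j$, let $\alpha_u$ and $\beta_u$ be the true excesses from $s_j$ to $u$ and from $u$ to $t_j$. Let $k_u=d_c(s_j,u)+d_c(u,t_j)-d_c(s_j,t_j)\ge0$. Then
\[
L_j(p)=\min\{b_j,\min_u(k_u+\alpha_u+\beta_u)\}.
\]
Replace each excess by its stored estimate, cap it at $b_j$, and round it down to a multiple of $\eta b_j$. This lowers the right side by at most $3\eta b_j$. Doing so for both $p$ and $p/2$ gives an estimate $\hat\Gamma_j$ within $3\eta b_j$ of $\Gamma_j$.

The estimate depends on at most $2\kappa$ rounded numbers at each terminal. Let a pattern $\pi$ specify all of them, so that $P\le(1+1/\eta)^{4\kappa}$. Let $Y_{j,\pi}$ indicate that the numbers at $t_j$ agree with $\pi$. Let $X_{j,\pi}$ be the corresponding indicator at $s_j$, multiplied by $(\hat\Gamma_j(\pi)/b_j-3\eta)_+$. Then
\[
\Gamma_j(p)-6\eta b_j\le b_j\max_\pi\min\{X_{j,\pi},Y_{j,\pi}\}=b_j\max_\pi X_{j,\pi}Y_{j,\pi}\le\Gamma_j(p).
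\]

\paragraph{Step 4.}
Apply Lemma~\ref{lem:round} with $\mu_j=w_jb_j$. We have $V\ge\opt/2-8\eta W\ge\opt/4$. By \eqref{eq:sandwich}, the resulting pricing satisfies $\rev_{p/2}\ge\opt^2/(16gP^2W)$. The approximation ratio is at most
\[
16gP^2\Lambda^\xi=O(\Lambda^{(8\kappa+1)\xi}\log\Lambda)=O(\Lambda^{1-\xi}).\qedhere
\]
\end{proof}

\appendix
\section{Omitted Proofs in Section~\ref{sec:hard}}\label{sec:appendix}

\subsection{Two known theorems}

A \emph{unique game} has two vertex sets $U,V$, an alphabet $[L]$, and a list $E$ of constraints $e=(u_e,v_e,\pi_e)$. Here $u_e\in U$, $v_e\in V$, and $\pi_e$ is a permutation of $[L]$. Its value is the largest fraction of constraints for which a labeling $\sigma$ satisfies $\pi_e(\sigma(u_e))=\sigma(v_e)$. We use the following consequence of the 2-to-2 Games Theorem.

\begin{theorem}[\cite{KMS}; see also \cite{BK}]\label{thm:ug}
For every $\zeta>0$ there is an $L$ such that it is NP-hard to distinguish unique games over $[L]$ of value at least $1/2-\zeta$ from those of value at most $\zeta$.
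\end{theorem}

We may assume that all vertices have the same degree. To see this, use two copies of $E$ as the new vertex sets. Whenever $u_e=u_{e'}$ and $v_{e'}=v_{e''}$, join the left vertex $e$ to the right vertex $e''$ by the constraint $\pi_{e'}$, with weight $1/(\deg u_{e'}\cdot\deg v_{e'})$. Every vertex now has total weight $1$. The value is unchanged, since a labeling of the copies acts as an independent random labeling of the original vertices.

Round the weights down to multiples of $1/\lceil|E|^2/\zeta\rceil$, restore the missing weight at each vertex with arbitrary constraints, and replace weights by multiplicities. This changes the value by at most $\zeta$. After renaming $\zeta$, we have regular games of value either at least $1/3$ or at most $\zeta$.

For $f:\Z_q^L\to[0,1]$, let $T_\rho f(z)$ be the expectation of $f$ when each coordinate of $z$ is independently kept with probability $\rho$ and otherwise replaced by a uniform symbol. The low-degree influence $I_i^{\le d}(f)$ is the Fourier weight of $f$ on the characters that involve coordinate $i$ and at most $d$ coordinates in all. These influences sum to at most $d$.

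\begin{theorem}[{\cite[Theorem 3.1]{DMR}}]\label{thm:dmr}
For all $q\ge2$, $\rho\in(0,1)$ and $\eta>0$ there are $d$ and $\tau>0$, independent of $L$, with the following property. If $f,g:\Z_q^L\to[0,1]$ satisfy $\min\{I_i^{\le d}(f),I_i^{\le d}(g)\}<\tau$ for every $i$, then
\[
\E[g\cdot T_\rho f]\le(\E f\cdot\E g)^{1/(1+\rho)}+\eta.
\]
\end{theorem}

In \cite{DMR} the main term is the probability that two $\rho$-correlated Gaussians fall in half-lines of measures $\E f$ and $\E g$. Two-function Gaussian hypercontractivity \cite[Section 11.1]{OD} bounds that probability by the main term above.

\subsection{Proof of Lemma~\ref{lem:game}}

Set $\rho=\theta^2$, $\lambda=q^{-1/\theta}$, $K_0=q^{2\theta}$ and $r=1+2\theta$. We choose $q$ so large that
\begin{equation}\label{eq:q}
\rho/3\ge q^{-\theta}\qquad\text{and}\qquad2(C_\theta K_0+1)\le q^{3\theta},
\end{equation}
where $C_\theta$ is the constant from Step 3 below, which depends only on $\theta$. Take $d,\tau$ from Theorem~\ref{thm:dmr} with $\eta=\lambda^2/(2q)$. Reduce the formula to a regular unique game with $\zeta=\eta(\tau/d)^2$.

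The sources of $\G$ are $U\times\Z_q^L$, its targets are $V\times\Z_q^L$, and its options are $\Z_q$. To sample from $\mu_{(u,z),a}$, choose a uniform constraint $(u,v,\pi)$ at $u$ and output $(v,y)$. Here, independently for each $i$, the symbol $y_{\pi(i)}$ equals $z_i-a$ with probability $\rho$ and is uniform otherwise. The game is balanced, by regularity. It has polynomial size, since $q$, $L$ and the integer $1/\rho$ are constants.

\paragraph{Completeness.}
Let $\sigma$ satisfy a third of the constraints, and put $Z=\{(v,y):y_{\sigma(v)}=0\}$. Then $\nu(Z)=1/q$. The option $a=z_{\sigma(u)}$ shows that $\E M\one_Z\ge\rho/3\ge q^{-\theta}$. The product set $Z^h$ therefore makes $\G^h$ a $Q^{-\theta}$-complete game.

\paragraph{Soundness.}
Suppose that the unique game has value at most $\zeta$. Step 1 proves a bound with an additive error, which would not survive taking powers. Steps 2 and 3 convert it into a norm bound, and Step 4 takes powers.

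\paragraph{Step 1.}
We claim that for all sets $A$ of sources and $Z$ of targets,
\begin{equation}\label{eq:additive}
\E[\one_AM\one_Z]\le\lambda\nu(A)+K_0\nu(Z)+\lambda^2.
\end{equation}
Let $a(u,z)$ be an option attaining $M\one_Z(u,z)$. Let $\alpha_u$ and $\beta_v$ be the densities of $A$ and $Z$ within $\{u\}\times\Z_q^L$ and $\{v\}\times\Z_q^L$. Write $z+a$ for the result of adding $a$ to every coordinate of $z$, and define
\[
g_u(z)=\frac1q\sum_{a\in\Z_q}\one[(u,z+a)\in A\text{ and }a(u,z+a)=a].
\]
Then $g_u$ takes values in $[0,1]$ and has mean $\alpha_u/q$. Let $f_v(y)=\one_Z(v,y)$. For $e=(u,v,\pi)$, let $f_e(z)=f_v(y)$, where $y_{\pi(i)}=z_i$. A change of variables gives
\[
\E[\one_AM\one_Z]=q\,\E_e\E[g_u\cdot T_\rho f_e].
\]

Each function $g_u$ or $f_v$ has at most $d/\tau$ coordinates of low-degree influence at least $\tau$. Label each vertex with a random such coordinate, if there is one. A constraint for which $g_u$ and $f_e$ share such a coordinate is satisfied with probability at least $(\tau/d)^2$. These constraints thus form a fraction of at most $\zeta(d/\tau)^2=\eta$. Applying Theorem~\ref{thm:dmr} to the others gives
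\[
\E[\one_AM\one_Z]\le\E_e\big[q(\alpha_u\beta_v/q)^{1/(1+\rho)}\big]+2q\eta.
\]
For $\alpha,\beta\in[0,1]$, we have $\alpha\le\alpha^\rho$, and the weighted AM--GM inequality yields
\[
q(\alpha\beta/q)^{1/(1+\rho)}\le(\lambda\alpha)^{\rho/(1+\rho)}\big((q/\lambda)^\rho\beta\big)^{1/(1+\rho)}\le\lambda\alpha+(q/\lambda)^\rho\beta.
\]
Since $(q/\lambda)^\rho=q^{\theta+\theta^2}\le K_0$ and $2q\eta=\lambda^2$, this proves \eqref{eq:additive}.

\paragraph{Step 2.}
We remove the additive error by setting aside a few sources. Let $(A^*,Z^*)$ maximize
\[
\Phi(A,Z)=\E[\one_AM\one_Z]-2\lambda\nu(A)-K_0\nu(Z).
\]
The maximum is at least $\Phi(\emptyset,\emptyset)=0$, so \eqref{eq:additive} gives $\nu(A^*)\le\lambda$. Let $B$ be the complement of $A^*$. For $A\subseteq B$ and any $Z$,
\[
\Phi(A\cup A^*,Z\cup Z^*)\ge\Phi(A,Z)+\Phi(A^*,Z^*),
\]
and hence $\Phi(A,Z)\le0$. Taking $A=\{x\in B:M\one_Z(x)>2\lambda\}$, we get
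\[
\E[\one_B(M\one_Z-2\lambda)_+]\le K_0\nu(Z).
\]
For $t\in[0,1]$ we have $t^{1+\theta}\le(2\lambda)^\theta t+2(t-2\lambda)_+$. Also $(2\lambda)^\theta\le2/q$, and $\E M\one_Z\le q\nu(Z)$ by balance. Therefore, for every $Z$,
\begin{equation}\label{eq:sets}
\E[\one_B(M\one_Z)^{1+\theta}]\le4K_0\nu(Z).
\end{equation}

\paragraph{Step 3.}
We pass from sets to functions. Let $f\ge0$, and put $Z_i=\{\omega:2^i<f(\omega)\le2^{i+1}\}$ for $i\in\Z$. For each $i$,
\[
Mf\le2^i+\sum_{l\ge0}2^{i+l+1}M\one_{Z_{i+l}}.
\]
Since $\sum_{l\ge0}\frac1{2(l+1)^2}<1$, the inequality $Mf(x)>2^{i+1}$ implies that $M\one_{Z_{i+l}}(x)>2^{-l}/(4(l+1)^2)$ for some $l$. By \eqref{eq:sets} and Markov's inequality,
\[
\Pr[x\in B,\ Mf(x)>2^{i+1}]\le4K_0\sum_{l\ge0}\big(4(l+1)^22^l\big)^{1+\theta}\nu(Z_{i+l}).
\]
Multiply by $2^{(i+2)r}$ and sum over $i$. Using $\sum_i2^{ir}\nu(Z_{i+l})\le2^{-lr}\E f^r$, we obtain
\[
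\E[\one_B(Mf)^r]\le C_\theta K_0\,\E f^r,\qquad C_\theta=4^{1+r}\sum_{l\ge0}\big(4(l+1)^2\big)^{1+\theta}2^{-\theta l}<\infty.
\]
For the remaining sources we use the bound $\E(Mf)^r\le q\E f^r$, which follows from Jensen's inequality and balance. Let $w=1$ on $B$ and $w=1/q$ on $A^*$. Then
\begin{equation}\label{eq:norm}
\E[w(Mf)^r]\le(C_\theta K_0+1)\E f^r
\qquad\text{and}\qquad
\E w^{-1/(r-1)}\le1+\lambda q^{1/(2\theta)}\le2.
\end{equation}

\paragraph{Step 4.}
Let $M_h$ be the operator of $\G^h$, and put $w_h(x_1,\dots,x_h)=\prod_iw(x_i)$. For $f\ge0$ on $\Omega\times\Omega^{h-1}$ and $x'\in\X^{h-1}$, define $f_{x'}(\omega)=M_{h-1}[f(\omega,\cdot)](x')$. Moving the maximum over the last $h-1$ options inside the expectation over the first target gives $M_hf(x,x')\le Mf_{x'}(x)$. By \eqref{eq:norm} and induction,
\[
\E[w_h(M_hf)^r]\le(C_\theta K_0+1)^h\,\E f^r.
\]
If $f$ takes values in $[0,1]$, then H\"older's inequality, \eqref{eq:norm} and \eqref{eq:q} give
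\[
\E M_hf\le\big(\E[w_h(M_hf)^r]\big)^{1/r}\big(\E w_h^{-1/(r-1)}\big)^{1-1/r}\le Q^{3\theta}(\E f)^{1/r}.
\]
Finally, $\beta^{1/r}\le Q^{1-1/r}(\beta+1/Q)$ for all $\beta\ge0$, as one checks separately for $\beta\ge1/Q$ and $\beta<1/Q$. Since $1-1/r\le2\theta$, the game $\G^h$ is $Q^{5\theta}$-sound. \qed

\end{document}
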